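\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\Cfb}{\mathscr C}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\CT}{\operatorname{CT}}
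\newcommand{\Res}{\operatorname{Res}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\lau}[1]{(\!(#1)\!)}
\newcommand{\pow}[1]{[\![#1]\!]}

\begin{document}

\title[Conformal blocks of quasi-lisse vertex operator algebras]{Twisted restricted conformal blocks of quasi-lisse vertex operator algebras: finiteness in every genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we prove that a quasi-lisse vertex operator algebra has finite-dimensional spaces of conformal blocks on every smooth projective curve. The modules are arbitrary irreducible ordinary modules, and may be twisted along a Galois cover. We restrict a conformal block to bottom levels and deform the resulting equations by a generic Hamiltonian flow. The deformed equations are controlled by a second theorem: in a conical Poisson variety with finitely many symplectic leaves, the normalization of every leaf closure has symplectic singularities. As an application, we obtain finite fusion rules and differential equations for products of intertwining operators, with no $C_1$-cofiniteness assumption.
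\end{abstract}

\keywords{vertex operator algebra, quasi-lisse, restricted conformal block, fusion rule, symplectic singularity}
\subjclass[2020]{17B69, 81T40, 14H10, 17B63, 14B05}
\maketitle
\tableofcontents

\section{Introduction}

A \emph{vertex operator algebra} (VOA) $V$ assigns a space of \emph{conformal blocks} to a curve whose marked points carry $V$-modules. The first question about this space is whether it is finite-dimensional. When $V$ is \emph{$C_2$-cofinite}, the answer is affirmative, by Zhu \cite{Z} in genus one and by Abe--Nagatomo \cite{AN} and Damiolini--Gibney--Tarasca \cite{DGT} in every genus. In genus zero, Li \cite{Li} and Huang \cite{H} obtained finite \emph{fusion rules} from cofiniteness conditions on the modules.

Many VOAs of current interest are not $C_2$-cofinite. Examples are affine VOAs and $W$-algebras at most admissible levels \cite{A}, and the VOAs of four-dimensional superconformal field theories with a nontrivial Higgs branch \cite{BR}. To treat them, Arakawa and Kawasetsu \cite{AK} introduced the \emph{quasi-lisse} condition: the \emph{associated variety} $X_V$ has finitely many symplectic leaves. It implies that the vacuum conformal blocks of an elliptic curve are finite-dimensional \cite{AK,EH}; see \cite{AEL} for further results in genus one. Van Ekeren and Heluani \cite[\S1]{EH} asked whether such Poisson-geometric conditions play the same role in arbitrary genus. For affine VOAs one can localize to the moduli of bundles and use that the global nilpotent cone is Lagrangian \cite{La,BD,Gi}. A general quasi-lisse VOA has no such moduli space. To our knowledge, finiteness has remained open in genus at least two, and even for fusion rules among ordinary modules.

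In the present work, we settle this finiteness problem. Our first main theorem (Theorem~\ref{thm:main}) states that, for every quasi-lisse $V$ of CFT-type, every smooth pointed curve, and all irreducible ordinary modules $M^1,\dots,M^r$,
\begin{equation}\label{eq:intro}
 \dim\Cfb(M^1,\dots,M^r)\le\kappa\prod_{i=1}^r\dim M^i(0),
\end{equation}
where $\Cfb$ is the space of conformal blocks and the constant $\kappa<\infty$ does not depend on the modules. The same holds for twisted modules on a Galois cover. We assume neither simplicity, nor self-duality, nor any semisimplicity.

Our starting point is the notion of \emph{restricted conformal block} of Gao, Liu, and Zhu \cite{GLZ}. On the three-pointed twisted projective line, they replace all modules but one by their bottom levels, and keep only the constrained part of the chiral Lie algebra. Filtering the outcome, they show that twisted fusion rules of a $C_2$-cofinite VOA are finite. We make the same restriction on an arbitrary curve. The symbols of the resulting equations cut out a space of sections of a bundle with fiber $X_V$. For a quasi-lisse VOA this space usually has positive dimension, so the filtration alone gives no bound. We therefore conjugate the equations by $\exp(\epsilon A)$, where $A$ is a generic combination of finitely many modes. This preserves the number of independent solutions, but it moves the symbols by a Hamiltonian flow. We show that the zero section is an isolated solution of the moved system, and $\kappa$ is its multiplicity. The idea of bounding a space of solutions by a generic rank comes from the work of Etingof and Schedler on Poisson traces \cite{ES,EGPRS}. The generic flow plays the role of a very stable bundle in \cite{La}.

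To isolate the zero section, we apply the residue theorem to the \emph{Liouville form} of a leaf. A section may pass through singular points of $X_V$, and we must know that the form acquires no poles there. This is the content of our second main theorem (Theorem~\ref{thm:sympl}): in any conical Poisson variety with finitely many leaves, the normalization of each leaf closure has \emph{symplectic singularities} in the sense of Beauville \cite{Be}. This property was known for particular families, such as nilpotent orbits \cite{Pa}, large symplectic quotients \cite{HSS}, and Coulomb branches \cite{Bel}. We are not aware of an earlier proof in general. Ours uses the log canonical modification of Odaka and Xu \cite{OX}.

The paper is organized as follows. In \S\ref{sec2}, we define restricted conformal blocks on a curve with a finite group action and compute the symbols of their equations. In \S\ref{sec3}, we prove the theorem on singularities. In \S\ref{sec4}, we study the deformed equations. In \S\ref{sec5}, we prove \eqref{eq:intro} and derive the applications. We close in \S\ref{sec6} with the affine and Heisenberg VOAs.

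\subsection*{Convention}
Terms are set in \textbf{bold} where they are defined. The ground field is $\C$, and a subscript $k$ denotes extension of scalars to a field $k$. We write $\CT$ for the constant term of a Laurent series in the variable $y$.

\section{Space of twisted restricted conformal blocks}\label{sec2}

\subsection{Preliminaries}
\emph{Throughout, $V=\bigoplus_{n\ge0}V_n$ is a VOA of CFT-type, so that $V_0=\C\mathbf 1$.} The quotient $R=V/C_2(V)=\bigoplus_{v\ge0}R_v$ is a Poisson algebra with product $a_{(-1)}b$ and bracket $a_{(0)}b$ \cite{Z}. The bracket has degree $-1$. Put $R_+=\bigoplus_{v>0}R_v$ and $X_V=\Spec R_{\rm red}$.

\begin{definition}[\cite{AK}]
The VOA $V$ is \textbf{quasi-lisse} if $R$ is finitely generated and $X_V$ has finitely many symplectic leaves.
\end{definition}

From now on $V$ is quasi-lisse, and $R$ is generated in degrees at most $v_0$. Let $g$ be an automorphism with $g^T=1$. We use admissible and ordinary $g$-twisted modules as in \cite{DLM}. Thus, if $ga=e^{2\pi i j/T}a$, the modes $a_{(n)}$ are indexed by $n\in\frac jT+\Z$.

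\begin{definition}
An admissible $g$-twisted module $M$ is \textbf{of finite type} if its bottom level $M(0)$ is finite-dimensional and generates $M$.
\end{definition}

Every irreducible ordinary module is of finite type. Put $y=z^{1/T}$, let $g$ act on $\C\lau y$ by $y\mapsto e^{-2\pi i/T}y$, and set $\cL_{\le v}=(V_{\le v}\otimes\C\lau y)^g$. An element $\beta=\sum a\otimes f$ of $\cL_{\le v}$, with each $a$ homogeneous, acts on $M$ by
\begin{equation}\label{eq:mode}
 \beta_M=\sum\Res_z f\,z^{\wt a-1}Y_M(a,z).
\end{equation}
The operator $(a\otimes y^{-j})_M$ raises degrees by $j/T$. Let $\bar\beta\in(R_v\otimes\C\lau y)^g$ be the image of the weight $v$ component of $\beta$. Extend the Poisson bracket $\C\lau y$-bilinearly. For $\beta\in\cL_{\le v}$ and $\beta'\in\cL_{\le v'}$, the commutator formula gives
\begin{equation}\label{eq:comm}
 [\beta_M,\beta'_M]=\beta''_M,\qquad \beta''\in\cL_{\le v+v'-1},\qquad \bar\beta''=\{\bar\beta,\bar\beta'\}.
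\end{equation}

\subsection{Restricting conformal blocks to bottom levels}\label{sec:datum}
Let $\Gamma$ be a finite group acting on $V$ by automorphisms, and acting faithfully on a connected smooth projective curve $C$. The trivial group is allowed. Let $D\subset C$ be a nonempty finite $\Gamma$-stable set containing every point with nontrivial stabilizer. Let $p_1,\dots,p_r$ represent its orbits.

The stabilizer of $p_i$ is cyclic, say of order $T_i$. Choose a formal coordinate $y_i$ at $p_i$ and a generator $g_i$ of the stabilizer acting by $y_i\mapsto e^{-2\pi i/T_i}y_i$. Put
\[
 z_i=y_i^{T_i},\qquad \cK=K_C(D),\qquad C^\circ=C\setminus\Gamma p_1 .
\]
Note that $C^\circ$ is affine. We abbreviate $g_1,y_1,z_1$ to $g,y,z$.

Let $\cV=\bigcup\cV_{\le v}$ be the vertex algebra bundle on $C\setminus D$ \cite{FBZ}, with the diagonal action of $\Gamma$. The coordinate $z_i$ trivializes $\cV$ on the punctured disc at $p_i$. Extend $\cV$ equivariantly across $D$ by declaring that the sections $z_i^{\wt a}a$ form a basis at $p_i$. Then
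\begin{equation}\label{eq:grV}
 \cV_{\le v}/\cV_{\le v-1}\cong V_v\otimes\cK^{-v}.
\end{equation}
We expand sections of $\cV\otimes\cK$ at $p_i$ in the basis $z_i^{\wt a}a\,dz_i/z_i$. An invariant section on $C\setminus D$ then acts on any $g_i$-twisted module by \eqref{eq:mode}.

\begin{definition}[\cite{FBZ,FS}]
Let $M^i$ be an admissible $g_i$-twisted module for $1\le i\le r$. A \textbf{conformal block} is a linear functional on $M^1\otimes\dots\otimes M^r$ that vanishes on the image of every $\sigma\in H^0(C\setminus D,\cV\otimes\cK)^\Gamma$. We denote the space of conformal blocks by $\Cfb(M^1,\dots,M^r)$.
\end{definition}

Assume that each $M^i$ is of finite type. Put $U^i=M^i(0)$, $M=M^1$, and
\[
 N=M\otimes U^2\otimes\dots\otimes U^r .
\]
An element of $H^0(C^\circ,\cV\otimes\cK)^\Gamma$ is called a \textbf{constrained section}. For $i\ge2$, its expansion at $p_i$ involves no negative power of $y_i$, so it preserves $U^i$. Hence it acts on $N$. The following definition carries that of \cite{GLZ} to arbitrary curves.

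\begin{definition}
A \textbf{restricted conformal block} is a linear functional on $N$ that vanishes on the image of every constrained section.
\end{definition}

\begin{proposition}\label{prop:restrict}
Restriction to $N$ embeds $\Cfb(M^1,\dots,M^r)$ into the space of restricted conformal blocks.
\end{proposition}
\begin{proof}
Let $\varphi$ be a conformal block vanishing on $N$. Fix $i\ge2$ and a mode $\beta$ at $p_i$. Since $C^\circ$ is affine, there is a section on $C\setminus D$ that agrees with $\beta$ to any prescribed order at $p_i$ and vanishes to any prescribed order at $p_j$ for $j\ne1,i$. It can be taken invariant by prescribing the translates on each orbit and averaging. Thus, inside $\varphi$, a mode acting on $M^i$ can be traded for an operator acting on $M^1$. Each $M^i$ is generated by $U^i$, so induction on the number of modes gives $\varphi=0$.
\end{proof}

\subsection{Symbols of the constrained sections}
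Let $F_dM$ be the span of the vectors $\beta^1_M\cdots\beta^s_Mu$, where $u\in U^1$, $\beta^j\in\cL_{\le v_j}$, and $\sum v_j\le d$. Put $F_dN=F_dM\otimes U^2\otimes\dots\otimes U^r$.

Let $\cP$ be the commutative algebra representing the functor
\[
 B\longmapsto\{\,g\text{-equivariant homomorphisms }\gamma\colon R\to B\pow y\text{ with }\gamma(R_+)\subset yB\pow y\,\}.
\]
An element $\alpha\in(R_v\otimes\C\lau y)^g$ defines $\langle\alpha\rangle\in\cP$ by $\langle\alpha\rangle(\gamma)=\CT\gamma(\alpha)$. We grade $\cP$ by $\deg\langle\alpha\rangle=v$. It is generated by the elements $\langle\alpha\rangle$ with $1\le v\le v_0$. For $v\ge1$, put
\[
 \cG_v=\bigl(R_v\otimes H^0(C^\circ,\cK^{1-v})\bigr)^\Gamma .
\]
Expansion at $p_1$ in the frame $(dz/z)^{1-v}$ embeds $\cG_v$ in $(R_v\otimes\C\lau y)^g$.

\begin{lemma}\label{lem:symbol}
The space $\gr N$ is a graded $\cP$-module generated by $\gr_0N=U^1\otimes\dots\otimes U^r$. For $v\ge1$ and $\beta\in\cL_{\le v}$, the map $\gr_dN\to\gr_{d+v}N$ induced by $\beta_M$ is multiplication by $\langle\bar\beta\rangle$. Moreover, every $\alpha\in\cG_v$ equals $\bar\sigma$ for some constrained section $\sigma$ of $\cV_{\le v}\otimes\cK$.
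\end{lemma}
\begin{proof}
By \eqref{eq:comm}, the induced maps on $\gr M$, which we call symbols, commute. If $\wt a>0$ and $j\le0$, then $(a\otimes y^{-j})_M$ preserves $U^1=F_0M$. Its symbol therefore vanishes on $U^1$, and hence on $\gr M$. Let $a(y)$ be the generating series $\sum_{j>0}\mathrm{symb}(a\otimes y^{-j})\,y^j$, summed over those $j$ for which $a\otimes y^{-j}$ is invariant.

The twisted Jacobi identity expresses a mode of $a_{(l)}b$, for $l=-1,-2$, in terms of products of a mode of $a$ and a mode of $b$, and modes of the vectors $a_{(l')}b$ with $l'>l$. For $l=-1$ it gives $(a_{(-1)}b)(y)=a(y)b(y)$. For $l=-2$ all these terms have filtration degree at most $\wt a+\wt b$, so $(a_{(-2)}b)(y)=0$. This proves the first two claims. The last follows from \eqref{eq:grV}, since $C^\circ$ is affine and $\Gamma$ is finite.
\end{proof}

\section{Singularities of the associated variety}\label{sec3}

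\subsection{Conical Poisson varieties}
A \textbf{conical Poisson variety} is a reduced affine scheme $X$ of finite type with a grading $\cO(X)=\bigoplus_{d\ge0}\cO(X)_d$, where $\cO(X)_0=\C$, and a Poisson bracket of degree $-\ell<0$.

Suppose $X$ has finitely many leaves. Equivalently, for each $m$, the locus where the bracket has rank at most $m$ has dimension at most $m$. The leaves are then smooth locally closed subvarieties \cite{BG,Ka1}, and they are $\Gm$-stable. The normalization of a leaf closure is Poisson \cite{Ka2}. It again has finitely many leaves, because the rank at a point is at least the rank at its image.

\begin{theorem}\label{thm:sympl}
Let $S$ be a leaf of a conical Poisson variety with finitely many leaves. Then the normalization of $\overline S$ has canonical singularities, and every differential form on $S$ extends to a regular form on any resolution of $\overline S$. In particular, this normalization has symplectic singularities.
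\end{theorem}

We argue by induction on $\dim S=2n$, and we may assume that $X$ is normal and $S$ is dense. Leaves have even dimension, so $X\setminus S$ has codimension at least two, and $S=X_{\rm reg}$. Let $\varpi$ be the symplectic form on $S$. It has weight $\ell$. It is exact, since $\ell\varpi=d\iota_{\mathsf{eu}}\varpi$ for the Euler field $\mathsf{eu}$. The form $\Omega=\varpi^n$ trivializes $K_X$ and has weight $n\ell$.

We use the following results.
\begin{enumerate}
\item[(M1)] There is a log resolution $\hat X\to X$, an isomorphism over $X_{\rm reg}$, such that the preimage $\hat E$ of the singular locus is a simple normal crossing divisor, and every vector field on $X$ lifts to a vector field tangent to $\hat E$ \cite[Cor.~4.7]{GKK}.
\item[(M2)] Since $K_X$ is Cartier, there is a projective birational morphism $f\colon\tilde X\to X$ from a normal variety, with reduced exceptional divisor $E$, such that $(\tilde X,E)$ is log canonical and $K_{\tilde X}+E$ is $f$-ample \cite{OX}. It is the $\operatorname{Proj}$ of $\bigoplus_m H^0(\hat X,m(K_{\hat X}+\hat E))$, and it is an isomorphism over the log canonical locus.
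\item[(M3)] A projective log canonical pair $(Y_0,\Delta_0)$ with $K_{Y_0}+\Delta_0$ ample has a finite automorphism group \cite{KP}.
\item[(M4)] If $X$ has canonical singularities, every differential form on $X_{\rm reg}$ extends to any resolution \cite[Thm.~1.4]{GKKP}.
\end{enumerate}

\subsection{Proof of Theorem~\ref{thm:sympl}}

\begin{proposition}\label{prop:lc}
The variety $X$ is log canonical.
\end{proposition}
\begin{proof}
Suppose not. We construct a nonzero pluricanonical form whose weight is too small.

\emph{Step 1: an exceptional divisor.} Write $H^0(\hat X,m(K_{\hat X}+\hat E))=\mathfrak a_m\Omega^{\otimes m}$, where $\mathfrak a_m\subset\cO(X)$ is a graded ideal. Hamiltonian vector fields preserve $\Omega$, so by (M1) they preserve $\mathfrak a_m$. Hence they lift to $\tilde X$, as does the $\Gm$-action.

Write $K_{\tilde X}+E=f^*K_X-E'$. Since $-E'$ is $f$-ample and exceptional, the negativity lemma shows that $E'$ is effective and is supported on the whole exceptional locus. For divisible $m$ we have $\mathfrak a_m\cO_{\tilde X}=\cO(-mE')$, so the lifted fields are tangent to $E$. The non-log-canonical locus is $f(E)$, and it is therefore a union of leaves. Let $X'$ be one of its irreducible components, with dense leaf $S'$ of dimension $2n'<2n$.

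Let $Y$ be the normalization of a component of $E$ that maps onto $X'$. By adjunction \cite[\S4.1]{Ko}, $(K_{\tilde X}+E)|_Y=K_Y+\Delta$, where $\Delta\ge0$ and $(Y,\Delta)$ is log canonical. The divisor $K_Y+\Delta$ is ample over $X'$. Below, $m$ is sufficiently divisible, and pluricanonical forms carry their natural $\Gm$-action.

\emph{Step 2: every nonzero homogeneous section $\zeta$ of $m(K_Y+\Delta)$ has weight at least $mn\ell$.} This line bundle is generated by the residues of the homogeneous elements of $\mathfrak a_m\Omega^{\otimes m}$, and these have weight at least $mn\ell$. Choose $x\in Y$ with $\zeta(x)\neq0$. The limit $x_0=\lim_{\lambda\to0}\lambda x$ exists because $Y$ is proper over $X$. Choose one of the generating sections, $\zeta'$, with $\zeta'(x_0)\ne0$. The homogeneous function $\zeta/\zeta'$ is regular at $x_0$ and nonzero on the orbit of $x$. Its weight is therefore nonnegative.

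\emph{Step 3: a form over $S'$.} Hamiltonian fields span the tangent spaces of $S'$. Their lifts have local flows near each compact fiber of $f$, and these flows preserve $(\tilde X,E)$. So $(Y,\Delta)$ is analytically locally trivial over $S'$. Its fiber $(Y_0,\Delta_0)$ is a projective log canonical pair, possibly disconnected, with $K_{Y_0}+\Delta_0$ ample. By (M3), the scheme of isomorphisms from $(Y_0,\Delta_0)$ to the fibers is a finite \'etale cover $S''\to S'$. Over $S''$ the family is a product.

Choose a nonzero section $\eta$ of $m(K_{Y_0}+\Delta_0)$ that is invariant under the finite group $\operatorname{Aut}(Y_0,\Delta_0)$, for instance a norm. It defines a relative pluricanonical form over $S'$. This form is independent of the local trivialization, so it is $\Gm$-invariant. If $\varpi'$ is the symplectic form of $S'$, then
\[
 \zeta=(\varpi'^{\,n'})^{\otimes m}\boxtimes\eta
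\]
is a nonzero section of $m(K_Y+\Delta)$ over $S'$, of weight $mn'\ell$.

\emph{Step 4: $\zeta$ has no other poles.} Let $P\subset Y$ be a prime divisor lying over $X'\setminus S'$. The restriction of $\ord_P$ to $\C(X')$ is a positive integer multiple of $\ord_{P'}$, for a prime divisor $P'$ on a resolution of $X'$. Let $u$ be a local equation of $P'$. By the induction hypothesis, $\varpi'^{\,n'}$ is regular along $P'$. So $\varpi'^{\,n'}=u\,\eta'$, where $\eta'$ has at most a logarithmic pole along $P'$.

Normalize this resolution in $S''$, and shrink it around the generic point of $P'$. We obtain a smooth variety $Z$ with a smooth divisor $P''$, along which $\eta'$ is still logarithmic. Then $\eta'^{\otimes m}\boxtimes\eta$ is an $m$-fold log canonical form on the log canonical pair
\[
 (Z\times Y_0,\ P''\times Y_0+Z\times\Delta_0).
\]
So it has a pole of order at most $m$ along every divisorial valuation centered on $Z\times Y_0$. This bound is unaffected by finite extensions of the function field, and so it holds along $P$. Hence $\ord_P\zeta\ge m\ord_P(u)-m\ge0$.

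Thus $\zeta$ is a global section of weight $mn'\ell<mn\ell$, which contradicts Step 2.
\end{proof}

\begin{proposition}\label{prop:can}
The variety $X$ has canonical singularities.
\end{proposition}
\begin{proof}
By Proposition~\ref{prop:lc}, the form $\Omega$ has at most simple poles on $\hat X$. Suppose its polar divisor is nonempty. By (M1), the image of this divisor in $X$ is a union of leaves. Let $X'$ be an irreducible component of the image, of dimension $2n'<2n$. Let $W$ be a stratum of the polar divisor that maps onto $X'$ and is minimal with this property. The iterated residue of $\Omega$ along $W$ is a nonzero top form. By minimality, it is regular over a dense open subset of $X'$.

Choose $f_1,\dots,f_{2n'}\in\cO(X)$ restricting to local coordinates at a general point of $X'$. The Pfaffian $\operatorname{Pf}(\{f_i,f_j\})$ is nonzero at such a point. By linear algebra,
\[
 \varpi^{n-n'}\wedge df_1\wedge\dots\wedge df_{2n'}=c\operatorname{Pf}(\{f_i,f_j\})\,\Omega,\qquad c\in\C^\times .
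\]
Let $Z\subset\hat X$ be a general fiber of $(f_1,\dots,f_{2n'})$. It is smooth and transversal to the strata of $\hat E$. The intersection $W\cap Z$ lies over a finite subset of $X'$, so it is smooth and projective. By the displayed identity, $\varpi^{n-n'}|_Z$ has logarithmic poles, and its iterated residue along $W\cap Z$ is a nonzero holomorphic form. Such a form has a nonzero de Rham class on every dense Zariski open subset \cite{De}.

On the other hand, $\varpi^{n-n'}$ is exact on $Z\setminus\hat E$, since $\varpi$ is exact and $n>n'$. So its iterated residue has class zero away from the deeper strata of $\hat E$. This is a contradiction.
\end{proof}

Theorem~\ref{thm:sympl} now follows from (M4).

\begin{corollary}
If $V$ is quasi-lisse, then the normalization of every irreducible component of $X_V$ has symplectic singularities.
\end{corollary}

\subsection{The Liouville form along arcs}
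We return to $X_V$, for which $\ell=1$. Write $\xi_a=\{a,\cdot\}$. The \textbf{Liouville form} $\theta$ of a leaf is the $1$-form determined, for homogeneous $a\in R$, by
\begin{equation}\label{eq:theta}
 \theta(\xi_a)=(\wt a)\,a,\qquad\text{so that}\qquad d\theta(\xi_a,\cdot)=-da .
\end{equation}
It is the contraction of the symplectic form with the Euler field, and it has weight one. The second identity follows from $d\theta(\xi_a,\xi_b)=\{a,b\}$.

Let $B$ be a domain over $\C$, $\gamma\colon R\to B$ a homomorphism, and $\delta$ a $\C$-derivation of $B$. The generic point of $\Spec B$ maps into some leaf $S$. Pulling back the Liouville form of $S$ and evaluating on $\delta$, we obtain $\theta(\gamma,\delta)\in\operatorname{Frac}B$. This element is unchanged when $\gamma$ is composed with a graded Poisson automorphism of $R$. For $u\in(\operatorname{Frac}B)^\times$, put $(u\cdot\gamma)(a)=u^{\wt a}\gamma(a)$. If $\delta u=0$, then
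\begin{equation}\label{eq:scale}
 \theta(u\cdot\gamma,\delta)=u\,\theta(\gamma,\delta).
\end{equation}

\begin{lemma}\label{lem:regular}
Let $B$ be a normal noetherian domain.
\begin{enumerate}
\item[(i)] We have $\theta(\gamma,\delta)\in B$.
\item[(ii)] If $x\in B$ is a prime element with $\delta x=0$ and $\gamma(R_+)\subset xB$, then $\theta(\gamma,\delta)\in xB$.
\end{enumerate}
\end{lemma}
\begin{proof}
By normality, we may localize at a prime of height one and assume that $B$ is a discrete valuation ring. Take a resolution of $\overline S$ that is an isomorphism over $S$. The map $\Spec B\to\overline S$ lifts to it by properness, and $\theta$ is regular on it by Theorem~\ref{thm:sympl}. This proves (i).

For (ii), localize at $(x)$ and adjoin $u=x^{1/v_0}$, with $\delta u=0$. Then $u^{-1}\cdot\gamma$ takes values in the discrete valuation ring $B[u]$. By (i) and \eqref{eq:scale}, $\theta(\gamma,\delta)$ has positive valuation.
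\end{proof}

\section{Deforming the classical equations}\label{sec4}

\subsection{The deformed algebra}
Fix homogeneous generators of $R$ of degrees between $1$ and $v_0$, and a common multiple $w\ge2$ of their degrees.

\begin{construction}\label{con:A}
Let $h_1,\dots,h_e$ be a basis of the $g$-invariants in the sum of the spaces $V_w\otimes y^{-j}$ with $1\le j\le w\deg\cK$. Let $k$ be an algebraic closure of the field $\C(c_1,\dots,c_e)$ of rational functions, and put
\[
 h=c_1h_1+\dots+c_eh_e .
\]
The derivation $\ad\bar h=\{\bar h,\cdot\}$ raises weights by $w-1\ge1$. For $v\ge1$ and $\alpha\in\cG_v$, define
\begin{equation}\label{eq:lalpha}
 \Lambda_\alpha=\sum_{j\ge0}\frac{(-1)^j}{j!}\bigl\langle(\ad\bar h)^j\alpha\bigr\rangle .
\end{equation}
The $j$-th term lies in degree $v+j(w-1)$ of $\cP_k$. Let $\cA_d$ be the quotient of $\cP_k/\cP_{k,>d}$ by the ideal generated by all the $\Lambda_\alpha$, and put $\cA=\varprojlim_d\cA_d$.
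\end{construction}

The algebra $\cA$ depends on $V$ and on the data of \S\ref{sec:datum}, but not on the modules.

\begin{lemma}\label{lem:noeth}
The algebra $\cA$ is a quotient of a power series ring over $k$ in finitely many variables.
\end{lemma}
\begin{proof}
The element $\langle\alpha\rangle$ vanishes when $\alpha$ has no negative power of $y$. The quotient of $(R_v\otimes\C\lau y)^g$ by such elements and by $\cG_v$ is $(R_v\otimes H^1(C,\cK^{1-v}))^\Gamma$, which is finite-dimensional. Taking $v\le v_0$, we see that $\cP/(\langle\alpha\rangle:\alpha\in\cG_v,\ v\ge1)$ is finitely generated. Since $\langle\alpha\rangle$ is the lowest term of $\Lambda_\alpha$, this algebra, extended to $k$, surjects onto the associated graded algebra of $\cA$. As $\cA$ is complete, the lemma follows.
\end{proof}

\subsection{Formal families of sections}
Let $\gamma\colon R\to k\pow{y,\tau}$ be a homomorphism with $\gamma(R_+)\subset(\tau)$. Then $\val_\tau\gamma(a)\ge\wt a/v_0$. Extending $\gamma$ linearly over $k\lau y$, we may therefore define a homomorphism
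\[
 \gamma_t=\gamma\circ\exp(-t\ad\bar h)\colon R\longrightarrow k\lau y[t]\pow\tau .
\]
We write $\gamma_1$ for its value at $t=1$.

\begin{lemma}\label{lem:arc}
Suppose $\dim_k\cA=\infty$. Then there is a $g$-equivariant homomorphism $\gamma\colon R\to k\pow{y,\tau}$ with the following properties.
\begin{enumerate}
\item[(i)] We have $0\ne\gamma(R_+)\subset(y)\cap(\tau)$.
\item[(ii)] For $v\ge1$, the map $\gamma_1|_{R_v}$ is the expansion at $p_1$, in the frame $(dz/z)^v$, of a $\Gamma$-equivariant map
\[
 s\colon R_v\longrightarrow H^0\bigl(C_k^\circ,\cK^v(-D)\bigr)\pow\tau .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:noeth}, $\cA$ is a complete noetherian local ring of positive dimension. It has a one-dimensional integral quotient, whose normalization is $k\pow\tau$. The composite $\cP_k\to\cA\to k\pow\tau$ is a homomorphism $\gamma$ satisfying (i). It annihilates every series \eqref{eq:lalpha}, which means that
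\[
 \CT\gamma_1(\alpha)=0\qquad\text{for all }\alpha\in\cG_v .
\]
Take the coefficient of one power of $\tau$ in $\gamma_1|_{R_v}$, and translate it by $\Gamma$ to the other points of $\Gamma p_1$. By averaging, the sum of its residues against every element of $R_v\otimes H^0(C^\circ,\cK^{1-v})$ is zero. By the strong residue theorem (Serre duality), it extends to a section of $R_v^*\otimes K_C\otimes\cK^{v-1}=R_v^*\otimes\cK^v(-D)$ on $C_k^\circ$. The extension is unique, and hence equivariant.
\end{proof}

Each $\partial/\partial c_i$ extends uniquely to $k$. Let $\delta$ be one of the derivations $\partial/\partial\tau$ and $\partial/\partial c_i$. It acts on all our rings through $k$ and $\tau$, and it kills $y$, $t$, and the functions on $C$.

\begin{proposition}\label{prop:identity}
For $\gamma$ as in Lemma~\ref{lem:arc}, we have
\begin{equation}\label{eq:identity}
 (w-1)\,\delta\bigl(\CT\gamma(\bar h)\bigr)+\int_0^1\CT\gamma_t(\delta\bar h)\,dt=0,
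\end{equation}
where $\delta\bar h=\sum_i\delta(c_i)\bar h_i$.
\end{proposition}
\begin{proof}
We first show that
\begin{equation}\label{eq:ends}
 \CT\theta(\gamma,\delta)=0=\CT\theta(\gamma_1,\delta).
\end{equation}
The first equality is Lemma~\ref{lem:regular}(ii) for $B=k\pow{y,\tau}$ and $x=y$.

For the second, note that $s$ is multiplicative because $\gamma_1$ is. On an affine open subset $O\subset C^\circ$ with a trivialization of $\cK$, it is a homomorphism from $R$ to the regular domain $\cO(O_k)\pow\tau$. By Lemma~\ref{lem:regular}(i) and \eqref{eq:scale}, the elements $\theta(s,\delta)$ glue to a $\Gamma$-invariant element of $H^0(C_k^\circ,\cK)\pow\tau$. By Lemma~\ref{lem:regular}(ii), it vanishes along $D\cap C^\circ$. Its coefficients are therefore regular $1$-forms on $C_k^\circ$. Their residues at the points of $\Gamma p_1$ are equal and sum to zero. Since the expansion at $p_1$ is $\theta(\gamma_1,\delta)\,dz/z$, this proves \eqref{eq:ends}.

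Next we compare the two ends of the flow. The derivation $\ad\bar h$ preserves every Poisson ideal. Hence $\gamma$, $\gamma_t$, and $\gamma_1$ annihilate the same Poisson ideals, and their generic points lie in the same leaf. So $\theta(\gamma_t,\delta)$, which lies in $k\lau y[t]\pow\tau$ by Lemma~\ref{lem:regular}(i), specializes to $\theta(\gamma,\delta)$ at $t=0$ and to $\theta(\gamma_1,\delta)$ at $t=1$.

The velocity of $\gamma_t$ is $-\xi_{\bar h}$, and $\gamma_t(\bar h)=\gamma(\bar h)$. Thus \eqref{eq:theta} gives
\[
 \theta(\gamma_t,\partial_t)=-w\,\gamma(\bar h),\qquad
 (\gamma_t^*d\theta)(\partial_t,\delta)=\delta\bigl(\gamma(\bar h)\bigr)-\gamma_t(\delta\bar h).
\]
Since $\partial_t$ and $\delta$ commute,
\[
 \partial_t\,\theta(\gamma_t,\delta)
 =\delta\,\theta(\gamma_t,\partial_t)+(\gamma_t^*d\theta)(\partial_t,\delta)
 =(1-w)\,\delta\bigl(\gamma(\bar h)\bigr)-\gamma_t(\delta\bar h).
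\]
Integrate from $0$ to $1$, take constant terms, and use \eqref{eq:ends}.
\end{proof}

We can now prove the main result of this section.

\begin{theorem}\label{thm:artin}
The number $\kappa=\dim_k\cA$ is finite.
\end{theorem}
\begin{proof}
Suppose not, and take $\gamma$ as in Lemma~\ref{lem:arc}. For $\delta=\partial/\partial\tau$, equation \eqref{eq:identity} says that $\CT\gamma(\bar h)$ is independent of $\tau$. It is divisible by $\tau$, so it is zero. For $\delta=\partial/\partial c_i$, equation \eqref{eq:identity} now reads
\begin{equation}\label{eq:moment}
 \int_0^1\CT\gamma_t(\bar h_i)\,dt=0\qquad(1\le i\le e).
\end{equation}

Let $\rho>0$ be the minimum of $\val_\tau\gamma(b)/\wt b$ over the generators $b$ of $R$. Then $\val_\tau\gamma(a)\ge\rho\wt a$ for all homogeneous $a$, and $\rho w$ is an integer. For $a\in R_w$, let $\lambda(a)\in yk\pow y$ be the coefficient of $\tau^{\rho w}$ in $\gamma(a)$. A suitable power of a generator attaining the minimum shows that $\lambda\ne0$.

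Since $\ad\bar h$ raises weights, $\lambda(a)$ is also the coefficient of $\tau^{\rho w}$ in $\gamma_t(a)$. This has two consequences. First, by Lemma~\ref{lem:arc}(ii), $\lambda$ extends equivariantly to $C_k^\circ$. It is regular at $p_1$, hence on all of $\Gamma p_1$. So each $\lambda(a)$ is a global section of $\cK^w$ on $C_k$. Second, \eqref{eq:moment} gives $\CT\lambda(\bar h_i)=0$ for all $i$. By equivariance and the choice of the $h_i$, each $\lambda(a)$ vanishes at $p_1$ to order greater than $w\deg\cK=\deg\cK^w$. Hence $\lambda=0$, a contradiction.
\end{proof}

\section{The finiteness of conformal blocks and fusion rules}\label{sec5}

\subsection{The finiteness of conformal blocks}

\begin{theorem}\label{thm:main}
Let $V$ be a quasi-lisse VOA of CFT-type, and let $C,\Gamma,p_1,\dots,p_r$ be as in \S\ref{sec:datum}. There is a constant $\kappa<\infty$ such that
\[
 \dim\Cfb(M^1,\dots,M^r)\le\kappa\prod_{i=1}^r\dim M^i(0)
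\]
for all $g_i$-twisted modules $M^i$ of finite type. Moreover, $\Cfb(M^1,\dots,M^r)$ is finite-dimensional for all finitely generated ordinary $g_i$-twisted modules $M^i$.
\end{theorem}
\begin{proof}
Let $\kappa$ be as in Theorem~\ref{thm:artin}. Choose homogeneous elements $m_1,\dots,m_\kappa\in\cP$ whose images form a basis of $\cA$, and a basis $\{u_b\}$ of $U^1\otimes\dots\otimes U^r$. Lift each $m_au_b\in\gr N$ to a vector $n_{ab}\in F_{\deg m_a}N$. By Proposition~\ref{prop:restrict}, it suffices to show that the number of linearly independent restricted conformal blocks is at most the number of pairs $(a,b)$.

Suppose that $\varphi_1,\dots,\varphi_q$ are linearly independent and that $q$ exceeds this number. Let $A=h_M$, acting on the first factor of $N_k$. Define
\[
 \Phi_j=\varphi_j\circ\exp(\epsilon A)\colon N_k\pow\epsilon\longrightarrow k\pow\epsilon .
\]
Since $\Phi_j\equiv\varphi_j$ modulo $\epsilon$, the $\Phi_j$ are linearly independent over $k\pow\epsilon$. Hence some nonzero $k\pow\epsilon$-linear combination $\Phi$ of them vanishes on all the vectors $n_{ab}$. For every constrained section $\sigma$ and every $u\in N_k$, we have
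\begin{equation}\label{eq:conj}
 \sum_{j\ge0}\frac{(-\epsilon)^j}{j!}\,\Phi\bigl(((\ad A)^j\sigma)\,u\bigr)
 =\Phi\bigl(e^{-\epsilon A}\sigma e^{\epsilon A}u\bigr)=0 .
\end{equation}

We pass to the leading part of $\Phi$. Put
\[
 \mu=\min\bigl\{\,d+(w-1)\val_\epsilon\Phi(u)\ :\ d\ge0,\ u\in F_dN_k\,\bigr\}.
\]
For $u\in F_dN_k$, let $\bar\Phi(\bar u)$ be the coefficient of $\epsilon^{(\mu-d)/(w-1)}$ in $\Phi(u)$. This coefficient is understood to be zero unless the exponent is a nonnegative integer. By the minimality of $\mu$, it depends only on the class $\bar u\in\gr_dN_k$. So $\bar\Phi$ is a nonzero linear functional on $\gr N_k$. It vanishes in degrees greater than $\mu$, and on each $m_au_b$.

Let $\alpha\in\cG_v$. By Lemma~\ref{lem:symbol}, $\alpha=\bar\sigma$ for a constrained section $\sigma$ of $\cV_{\le v}\otimes\cK$. The action of $\sigma$ on $U^2,\dots,U^r$ commutes with $A$ and preserves $F_dN_k$, so it contributes nothing in degree $v\ge1$. By \eqref{eq:comm} and Lemma~\ref{lem:symbol}, the operator $(\ad A)^j\sigma$ raises the filtration by at most $v+j(w-1)$, and its symbol is $\langle(\ad\bar h)^j\alpha\rangle$. For $u\in F_dN_k$, take the coefficient of $\epsilon^{(\mu-d-v)/(w-1)}$ in \eqref{eq:conj}. We obtain
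\[
 \bar\Phi(\Lambda_\alpha\bar u)=0 .
\]
Therefore, for each $b$, the functional $m\mapsto\bar\Phi(mu_b)$ on $\cP_k$ factors through $\cA_\mu$. It vanishes on $m_1,\dots,m_\kappa$, which span $\cA_\mu$. Since the $u_b$ generate $\gr N_k$, we get $\bar\Phi=0$. This contradiction proves the inequality.

For the last claim, filter a finitely generated ordinary module by the submodules generated by its successive weight spaces. This gives a finite filtration with quotients of finite type. The claim follows because $\Cfb$ is left exact in each variable.
\end{proof}

\subsection{Fusion rules and differential equations}
The following corollary extends the finiteness result of \cite[\S6]{GLZ} from $C_2$-cofinite to quasi-lisse VOAs. The case $g=1$ gives the untwisted fusion rules.

\begin{corollary}
Let $g$ be an automorphism of finite order of a quasi-lisse VOA $V$. There is a constant $\kappa=\kappa(V,g)$ such that
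\[
 N\binom{M^3}{M^1\;M^2}\le\kappa\,\dim M^1(0)\,\dim M^2(0)\,\dim M^3(0)
\]
for every irreducible ordinary module $M^1$ and all irreducible ordinary $g$-twisted modules $M^2$ and $M^3$.
\end{corollary}
\begin{proof}
Let $T$ be the order of $g$. Let $C$ be the $T$-fold cyclic cover of the $z$-line branched over $0$ and $\infty$, with $\Gamma=\langle g\rangle$, and let $D$ be the preimage of $\{1,0,\infty\}$. Attach $M^1$, $M^2$, and $(M^3)'$ to these three points.

An intertwining operator $I$ is determined by the functional $\langle v_3',I(v_1,1)v_2\rangle$. The invariant sections on $C\setminus D$ are spanned by $a\,z^{m+j/T}(z-1)^l\,dz$, where $ga=e^{2\pi ij/T}a$ and $m,l\in\Z$. Invariance of the functional under these sections is the component form of the twisted Jacobi identity \cite[\S2]{GLZ}. So it is a conformal block, and Theorem~\ref{thm:main} applies.
\end{proof}

Huang \cite{H} derived differential equations for products of intertwining operators among $C_1$-cofinite modules. For quasi-lisse VOAs, the existence of an equation needs no such hypothesis.

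\begin{corollary}
Let $\mathcal Y_1$ and $\mathcal Y_2$ be composable intertwining operators among irreducible ordinary modules of a quasi-lisse VOA. Then each formal series
\[
 \langle v_4',\mathcal Y_1(v_1,1)\mathcal Y_2(v_2,x)v_3\rangle
\]
satisfies a nonzero linear differential equation in $x$ with coefficients in $\C(x)$.
\end{corollary}
\begin{proof}
An algebraic closure of $\C(x)$ is isomorphic to $\C$ as a field, and the quasi-lisse condition is preserved by extension of scalars. So Theorem~\ref{thm:main} applies to the projective line over this field, marked at $\infty,1,x,0$. It shows that the coinvariants over $\C(x)$ are finite-dimensional. By the Jacobi identity, the series defines a $\C(x)$-linear map on these coinvariants. The classes of $v_4'\otimes v_1\otimes L_{-1}^jv_2\otimes v_3$, for $j\ge0$, are linearly dependent, and $L_{-1}$ acts on the series as $d/dx$.
\end{proof}

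\begin{remark}
We prove finiteness only. We do not show that these equations have regular singular points, or that the dimension in Theorem~\ref{thm:main} is independent of the curve. Nor do we treat the higher chiral homology groups considered in \cite{EH}.
\end{remark}

\section{The affine and Heisenberg VOAs}\label{sec6}
In this section, $\Gamma$ is trivial, $C$ has positive genus, and one marked point carries the vacuum module.

\subsection{The affine VOA case}
Let $V$ be the simple affine VOA of $\mathfrak{sl}_2$ at a non-integral admissible level. Then $X_V$ is the nilpotent cone \cite{A}, so $V$ is quasi-lisse but not $C_2$-cofinite. For a nonzero nilpotent element $x\in\mathfrak{sl}_2$ and a holomorphic $1$-form $\eta$ on $C$, the section $\eta\otimes x$ solves the undeformed equations $\langle\alpha\rangle=0$. Hence $\cP/(\langle\alpha\rangle)$ is infinite-dimensional, and the deformation in Construction~\ref{con:A} is needed. Here Theorem~\ref{thm:main} recovers the finiteness that also follows from localization \cite{BD}.

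\subsection{The Heisenberg VOA case}
Let $V$ be the Heisenberg VOA of rank one. Then $R$ is a polynomial ring in one variable with zero bracket, and every point of $X_V$ is a leaf. The space of coinvariants is the symmetric algebra of $H^1(C,\cO_C)$ \cite[Ch.~9]{FBZ}, which is infinite-dimensional. So the hypothesis on the leaves cannot be dropped from Theorem~\ref{thm:main}.

\end{document}
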